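\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\osc}{\operatorname{osc}}

\title{Iterating a single random circle map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a random circle diffeomorphism such that $F(0)$ is uniform and $\log F'$ is, up to an additive constant, an independent Brownian bridge. Its law is the Malliavin--Shavgulidze measure. We prove that $F$ almost surely has a periodic orbit, and is in fact Morse--Smale. We also prove that the Dubins--Freedman homeomorphism followed by a uniform rotation almost surely has a periodic orbit, which answers a question of Downarowicz, Mauldin and Warnock. Both results rest on a deterministic one: for every circle homeomorphism $g$ and almost every $t$, either $g+t$ has a periodic orbit, or the occupation measures of its orbits converge to a measure with a square integrable density.
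\end{abstract}

\noindent{\footnotesize\emph{AMS subject classifications.} Primary 37E10, 37E45; secondary 60J65, 28A75.}

\section{Introduction}

Let $B$ be a standard Brownian bridge on $[0,1]$, extended periodically to $\R$, and let $T$ be an independent uniform variable on $[0,1]$. Given $\sigma>0$ and a continuous $1$-periodic function $u$, set
\begin{equation}\label{MS}
\phi:=u+\sigma B,\qquad
g(x):=\frac{\int_0^x e^{\phi}}{\int_0^1 e^{\phi}},\qquad F:=g+T .
\end{equation}
Then $F$ induces a $C^1$ diffeomorphism of the circle $\T=\R/\mathbb Z$. For $u=0$ its law is the Malliavin--Shavgulidze measure, introduced as a quasi-invariant substitute for Haar measure on the group of diffeomorphisms. Triestino \cite{Tri} studied the dynamics of $F$ under this measure. He showed that the periodic orbits are almost surely hyperbolic when there are any, and left open whether they exist almost surely.

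The same question arises for an older model. The Dubins--Freedman homeomorphism $g$ of $[0,1]$ is built by choosing $g(1/2)$ uniformly, then $g(1/4)$ and $g(3/4)$ uniformly and independently in the ranges still allowed, and so on \cite{DF}. Downarowicz, Mauldin and Warnock \cite{DMW} composed it with a uniform rotation. They proved that every rational rotation number has positive probability, and asked whether the rotation number is almost surely rational. As far as we know, both questions have remained open.

Smooth dynamics would suggest a negative answer. If $g$ is a $C^3$ diffeomorphism, then $g+t$ has no periodic orbit for a set of $t$ of positive measure, by a theorem of Herman \cite{Her}. This set is known to be negligible for maps with a critical point \cite{Swi} and for maps with a break \cite{KV}. Those proofs control the distortion of high iterates, using the smoothness of $g$ away from its singularities. The two random models have no such smoothness, and even Denjoy's theorem does not apply to them.

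We show that the answer is nevertheless positive in both cases. By a \emph{circle homeomorphism} we mean an increasing homeomorphism $f$ of $\R$ with $f(x+1)=f(x)+1$, or the map of $\T$ it induces. Its rotation number $\rho(f)=\lim f^n(x)/n$ is rational if and only if $f$ has a periodic orbit in $\T$. A circle diffeomorphism is \emph{Morse--Smale} if it has finitely many periodic orbits, at least one, and none of them has multiplier $1$.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] For every $\sigma>0$ and every $u$, the diffeomorphism $F$ in \eqref{MS} almost surely has a rational rotation number and is Morse--Smale.
\item[(ii)] If $g$ is a circle homeomorphism with $g'=0$ almost everywhere, then $\rho(g+t)$ is rational for almost every $t$. In particular, the Dubins--Freedman homeomorphism composed with an independent uniform rotation almost surely has a rational rotation number.
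\end{enumerate}
\end{theorem}

When $\rho(f)$ is irrational, the occupation measures $n^{-1}\sum_{j<n}\delta_{f^j(x)}$ converge, for every $x$, to the unique invariant probability measure of $f$. We shall deduce Theorem \ref{main} from the following property of this limit, which requires no regularity of the maps.

\begin{theorem}\label{density}
Let $(f_t)_{0\le t\le1}$ be a continuous family of circle homeomorphisms such that $f_s\ge f_t+(s-t)$ whenever $s\ge t$. Write $\rho(t)=\rho(f_t)$ and $\cI=\{t:\rho(t)\notin\mathbb Q\}$. Then, for almost every $t\in\cI$, the invariant probability measure $\mu_t$ of $f_t$ has a density $h_t$, and
\begin{equation}\label{L2}
1\le\int_\T h_t(x)^2\dd x\le\rho'(t)<\infty .
\end{equation}
\end{theorem}

The closest results we know concern smooth diffeomorphisms. Tsujii \cite{Tsu} proved that, for $g$ of class $C^3$ and almost every $t$, the number $\rho(g+t)$ is rational or of Roth type; in the second case the conjugacy to a rotation is differentiable. Matsumoto \cite{Mat} proved that, for $g$ of class $C^\infty$, the upper derivative of $\rho$ is at least $1$ on $\cI$. Theorem \ref{density} may also be viewed as a nonlinear analogue of Kotani theory and of the Deift--Simon inequality for Schr\"odinger cocycles \cite{DS}.

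Our use of sparse configurations comes from the work of Curien and Konstantopoulos \cite{CK} on the iteration of \emph{independent} Brownian motions. They follow the images of finitely many points, and observe that the Gaussian law of these images is uniformly non-degenerate as long as the configuration is \emph{sparse}. They also obtain a square integrable density for the limiting occupation measure from a two-point computation. Here a different two-point computation gives the density, and the density forces the orbits to be sparse. A sparse orbit meets fresh Brownian increments at a positive fraction of its steps, much as if the successive maps were independent. The resulting fluctuations of $\log(F^n)'$ turn out to be incompatible with the existence of the density.

Section 2 contains the proofs of Theorem \ref{density} and Theorem \ref{main}(ii). Section 3 treats the Brownian model, and Section 4 collects some consequences and open questions. Throughout, $|A|$ is the Lebesgue measure of a set $A$.

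\section{Occupation measures}

This section is entirely deterministic, except for its last lines. We use the following classical facts \cite[Chapter 11]{KH}. The rotation number is continuous and nondecreasing in $f$. If $\alpha=\rho(f)$ is irrational, the invariant measure $\mu$ has no atom. Viewing $\mu$ as a periodic measure on $\R$, the continuous nondecreasing function $H(x)=\int_0^x\dd\mu$ satisfies
\begin{equation}\label{semi}
H(x+1)=H(x)+1,\qquad H\circ f=H+\alpha .
\end{equation}

\subsection{A two-point inequality}

Fix a family as in Theorem \ref{density}. We first compare two points sampled from the occupation measures at two different parameters.

\begin{proposition}\label{twopoint}
For $t<s$ in $\cI$,
\[
\int_\T\mu_s([x,x+s-t])\,\mu_t(\mathrm dx)=\int_\T\mu_t([y-(s-t),y])\,\mu_s(\mathrm dy)\le\rho(s)-\rho(t).
\]
\end{proposition}

\begin{proof}
The equality follows from Fubini's theorem and periodicity. Let $H$ be the function \eqref{semi} of $f_t$. The function $H\circ f_s-H$ is periodic, and its sum along $n$ steps of an orbit of $f_s$ is $H(f_s^n(x))-H(x)=n\rho(s)+O(1)$. Its $\mu_s$-integral is therefore $\rho(s)$. On the other hand,
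\[
H(x)=H(f_t(x))-\rho(t)\le H\big(f_s(x)-(s-t)\big)-\rho(t).
\]
Hence $\rho(s)-\rho(t)\ge\int[H(f_s(x))-H(f_s(x)-(s-t))]\,\mu_s(\mathrm dx)$. We conclude by the invariance of $\mu_s$ under $f_s$.
\end{proof}

\begin{remark}
Formulas of this type for increments of rotation numbers are not new; see Duarte, Gorodetski and Kleptsyn \cite{DGK}. The difficulty in using them here is that the left-hand side pairs two different measures, so it is not a squared norm.
\end{remark}

We therefore gather all the $\mu_t$ into one measure on the plane,
\[
\nu(\mathrm dt,\mathrm dx):=\mathbf 1_{\cI}(t)\dd t\;\mu_t(\mathrm dx).
\]
This is well defined because $t\mapsto\mu_t$ is weakly continuous on $\cI$, by uniqueness of the invariant measure. It is convenient to use the coordinates $z=(t,w)$, where $w=2x-t$. The condition $0\le x'-x\le t'-t$ then reads $|w'-w|\le t'-t$. Introduce the double cones
\[
\Gamma(z,r):=\{z'=(t',w'):\ |w'-w|\le|t'-t|\le r\}.
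\]
Let $S$ be the strip $\{0\le x<1\}$ and put $\Delta=\rho(1)-\rho(0)$. Since $\int_0^{1-v}(\rho(t+v)-\rho(t))\dd t\le v\Delta$, applying Proposition \ref{twopoint} to each half of the cone gives
\begin{equation}\label{energy}
\int_S\nu(\Gamma(z,r))\,\nu(\mathrm dz)\le2\int_0^r v\Delta\dd v=\Delta r^2\qquad(r>0).
\end{equation}

\subsection{From cones to squares}

A measure can give little mass to cones by living on a curve transverse to them. Our measure cannot do this. Indeed, if $\varphi$ is Lipschitz, then the level set $\{w:\varphi(w)=t\}$ is countable for almost every $t$, by Banach's indicatrix theorem. Since the $\mu_t$ have no atoms,
\begin{equation}\label{graph}
\nu\big(\{t=\varphi(w)\}\big)=0\quad\text{for every Lipschitz function }\varphi .
\end{equation}
The next lemma is an adaptation of a covering argument of Besicovitch and Federer for purely unrectifiable sets, see \cite[Lemma 15.14]{Mattila}.

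\begin{lemma}\label{cones}
Let $E$ be a Borel subset of a square of side $r$ in the coordinates $(t,w)$. Suppose that $\nu(\Gamma(z,v))\le\theta v$ for all $z\in E$ and all $0<v\le2r$. Then $\nu(E)\le18\,\theta r$.
\end{lemma}

\begin{proof}
By inner regularity we may assume that $E$ is compact. For $z=(t,w)\in E$ let
\[
\eta(z):=\max\{|t'-t|:\ (t',w')\in E,\ |w'-w|\le|t'-t|/4\}\in[0,r].
\]
This function is upper semicontinuous. Any two points of $E_0=\{\eta=0\}$ satisfy $|t'-t|\le4|w'-w|$. Thus $E_0$ lies on a Lipschitz graph, and $\nu(E_0)=0$ by \eqref{graph}.

Now let $\eta=\eta(z)>0$, and let $z^*=(t^*,w^*)\in E$ attain the maximum. Consider a point $z'\in E$ whose coordinate $w'$ lies in $J(z):=(w-\eta/4,w+\eta/4)$. By maximality, $|t'-t|\le\eta$. If $|t'-t|\ge\eta/4$, then $z'\in\Gamma(z,\eta)$. Otherwise $3\eta/4\le|t'-t^*|\le5\eta/4$ and $|w'-w^*|\le\eta/2$, so that $z'\in\Gamma(z^*,2\eta)$. Consequently
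\[
\nu\big(E\cap\{w'\in J(z)\}\big)\le3\theta\eta=6\theta|J(z)| .
\]
The $w$-projection of any compact subset of $E\setminus E_0$ is covered by finitely many intervals $J(z)$. After discarding redundant ones, no point belongs to more than two of them. They all lie in an interval of length $3r/2$, so their lengths add up to at most $3r$. The lemma follows.
\end{proof}

\subsection{Density of $\mu_t$}

\begin{proof}[Proof of Theorem \ref{density}]
For $r>0$ define
\[
M_r(z):=\sum_{k\ge0}\frac{\nu(\Gamma(z,2^{1-k}r))}{2^{-k}r}.
\]
Then $\nu(\Gamma(z,v))\le vM_r(z)$ for $0<v\le2r$, and \eqref{energy} gives $\int_SM_r\dd\nu\le8\Delta r$. Fix $\lambda>0$. By Markov's inequality, $\nu(S\cap\{M_r>\lambda r\})\le8\Delta/\lambda$. By Lemma \ref{cones}, the set $\{M_r\le\lambda r\}$ has mass at most $18\lambda r^2$ in each square of side $r$.

A compact set $A\subset S$ of zero area meets $o(r^{-2})$ squares of a grid of mesh $r$. Letting $r\to0$, we obtain $\nu(A)\le8\Delta/\lambda$. As $\lambda$ is arbitrary, $\nu(A)=0$. So $\nu$ is absolutely continuous, and we write $\nu=h_t(x)\dd t\dd x$. For almost every $t\in\cI$, the function $h_t$ is then a density of $\mu_t$.

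We return to the coordinates $(t,x)$, in which the triangle
\[
\Gamma^+_r(t,x):=\{(s,y):0\le y-x\le s-t\le r\}
\]
has area $r^2/2$. By Lebesgue's differentiation theorem, $2r^{-2}\nu(\Gamma_r^+(t,x))\to h_t(x)$ for almost every $(t,x)$. Moreover the monotone function $\rho$ has a finite derivative almost everywhere. Fatou's lemma and Proposition \ref{twopoint} now give, for almost every $t\in\cI$,
\[
\int_\T h_t^2\le\liminf_{r\to0}\frac2{r^2}\int_\T\nu(\Gamma_r^+(t,x))\,\mu_t(\mathrm dx)
\le\lim_{r\to0}\frac2{r^2}\int_0^r\big(\rho(t+v)-\rho(t)\big)\dd v=\rho'(t).
\]
The lower bound in \eqref{L2} is the Cauchy--Schwarz inequality.
\end{proof}

Since $\rho$ is continuous and monotone, it maps its Stieltjes measure to Lebesgue measure on $[\rho(0),\rho(1)]$. Thus \eqref{L2} implies that, for every Borel set $A\subset\R$,
\begin{equation}\label{pull}
|\cI\cap\rho^{-1}(A)|\le\int_{\cI\cap\rho^{-1}(A)}\|h_t\|_2^2\dd t\le\big|A\cap[\rho(0),\rho(1)]\big| .
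\end{equation}

\subsection{Singular homeomorphisms}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
If $g'=0$ almost everywhere, the Stieltjes measure of $g$ is singular. So there is a Borel set $A\subset\T$ with $|A|=1$ and $|g(A)|=0$. An absolutely continuous invariant probability measure of $g+t$ would give full mass to $A$, hence also to the null set $g(A)+t$, which is absurd. By Theorem \ref{density}, $|\cI|=0$.

The Dubins--Freedman homeomorphism is known to be singular \cite{DF}, and the proof is short. Let $I_n(x)$ be the dyadic interval of length $2^{-n}$ containing a fixed point $x$. Then $2^n|g(I_n(x))|$ is a product of $n$ independent copies of $2U$, with $U$ uniform on $[0,1]$. As $E[\log2U]<0$, this product tends to $0$ almost surely. By Fubini's theorem, almost surely $g'=0$ almost everywhere. Finally, the order in which $g$ and the rotation are composed is irrelevant, because the two compositions are conjugate.
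\end{proof}

\section{Orbits of the Brownian diffeomorphism}

From now on $F$ is given by \eqref{MS}. For $x_0\in\T$ we write $x_j=F^j(x_0)\in\T$. The next notion is a weakening of the one in \cite{CK}, suited to a growing number of points.

\begin{definition}
Let $M$ and $n$ be positive integers. A point $x_j$ of $(x_0,\dots,x_n)$ is \emph{isolated} if it is at distance more than $1/(Mn)$ from $x_k$ for every $k\ne j$, $k\le n$. The configuration is \emph{$M$-sparse} if at least $n/4$ of the points $x_j$ with $j\le n/2$ are isolated.
\end{definition}

Among the indices $j\in(n/2,n]$, let $q$ be the one for which $x_j$ is met first when we move in the positive direction from $x_0$. In case of a tie we take the smallest such index. The following proposition says that the derivative of $F^q$ along a sparse orbit is unlikely to be close to $1$.

\begin{proposition}\label{anti}
For every $M$,
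\[
\lim_{\varepsilon\to0}\ \limsup_{n\to\infty}\ \sup_{x_0\in\T}\
P\Big((x_0,\dots,x_n)\text{ is $M$-sparse and }|\log(F^q)'(x_0)|\le\varepsilon\Big)=0 .
\]
\end{proposition}

To prove it we condition on the whole configuration. This fixes the value of $F$ at each point of the orbit. We shall see that at an isolated point it leaves fluctuations of order $n^{-1/2}$ in $\log F'$, and that these are independent from one point to another.

\subsection{One cell}

Put $\delta=1/(Mn)$. A \emph{cell} is an interval $c=[y,y+\delta)\subset[0,1]$, and its \emph{core} is $[y+\frac{5\delta}{12},y+\frac{7\delta}{12})$. For $i=1,2,3$, let $\psi_{c,i}\ge0$ be the tent function with slopes $\pm\sqrt{3/\delta}$ supported by the $i$th third of $c$. Then
\begin{equation}\label{tent}
\int(\psi_{c,i}')^2=1,\qquad\max\psi_{c,i}=\sqrt{\delta/12},\qquad\psi_{c,2}\ge\sqrt\delta/7\ \text{ on the core}.
\end{equation}
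Fix a family of disjoint cells. As in L\'evy's construction, the variables $Z_{c,i}=\int\psi_{c,i}'\dd B$ are independent standard normal variables. They are independent of $B^\perp=B-\sum_{c,i}Z_{c,i}\psi_{c,i}$. We set $\phi^\perp=u+\sigma B^\perp$ and $Z_c=(Z_{c,1},Z_{c,2},Z_{c,3})$.

In this subsection we condition on $\phi^\perp$, consider a single cell, and drop the index $c$. For $z\in\R^3$ let $\phi_z=\phi^\perp+\sigma\sum_iz_i\psi_i$, and let $m_i(z_i)$ be the integral of $e^{\phi_z}$ over the $i$th third of the cell. Each $m_i$ is an increasing diffeomorphism from $\R$ onto $(0,\infty)$. For $x$ in the core, let $b(z_2)=\int_{y+\delta/3}^xe^{\phi_z}$. We are going to condition on the two integrals
\[
A:=\int_ce^\phi=m_1(Z_1)+m_2(Z_2)+m_3(Z_3),\qquad
L_x:=\int_y^xe^\phi=m_1(Z_1)+b(Z_2).
\]

Both conditionings are elementary changes of variables. Given $A$, the pair $(Z_1,Z_2)$ has a density proportional to $e^{-|z|^2/2}/m_3'(z_3)$, where $z_3$ is determined by $\sum m_i(z_i)=A$. We always use this version of the conditional law. Under it, for \emph{every} $A$ and every $x$ in the core, further conditioning on $L_x$ confines $Z$ to the curve
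\begin{equation}\label{curve}
m_1(z_1)=L_x-b(z_2),\qquad m_3(z_3)=A-L_x-\big(m_2(z_2)-b(z_2)\big),
\end{equation}
and gives $Z_2$ a probability density
\begin{equation}\label{cond}
p(z_2)=\text{const}\cdot\frac{e^{-|z|^2/2}}{m_1'(z_1)\,m_3'(z_3)} .
\end{equation}
The curve is parametrized by $z_2$ in an open half-line, at whose endpoint $z_1$ or $z_3$ tends to $-\infty$.

\begin{lemma}\label{onecell}
Let $R\ge1$. Suppose that $\osc_c\phi^\perp\le1$ and $\sigma(R+1)\sqrt\delta\le1$. Then, for every interval $J$,
\[
P(Z_2\in J\mid A,L_x)\le51R\,|J|+P(|Z|>R\mid A,L_x).
\]
\end{lemma}

\begin{proof}
It suffices to prove that $p(z_2)\le51R$ at the points of the curve where $|z|\le R$. On the ball $|z|\le R+1$, \eqref{tent} shows that $\osc_c\phi_z\le2$. Since $m_i'=\sigma\int\psi_ie^{\phi_z}$, the three derivatives $m_i'(z_i)$ agree up to a factor $e^2$ on this ball. We also have $0\le b'\le m_2'$ and $0\le m_i''/m_i'\le\sigma\max\psi_i\le1$.

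Differentiating \eqref{curve}, we find that $|\mathrm dz_1/\mathrm dz_2|$ and $|\mathrm dz_3/\mathrm dz_2|$ are at most $e^2$ inside the ball. Hence, by \eqref{cond},
\[
\Big|\frac{\mathrm dz}{\mathrm dz_2}\Big|\le11,\qquad
\Big|\frac{\mathrm d\log p}{\mathrm dz_2}\Big|\le11(R+1)+2e^2\le37R .
\]
Start from a point with $|z|\le R$, and move $z_2$ by at most $1/(37R)$ in either direction. The curve stays in the ball, and $p$ stays above $p(z_2)/e$. Since $p$ has integral one, $p(z_2)\le37eR/2\le51R$.
\end{proof}

\subsection{The whole orbit}

We shall add up the contributions of the cells with the Kolmogorov--Rogozin inequality \cite{Ess}. Write $Q(X;l)=\sup_aP(a\le X\le a+l)$. The inequality states that, for independent real variables $X_i$ and $0<l\le l'$,
\begin{equation}\label{KR}
Q\Big(\sum_iX_i;\,l'\Big)\le C\,\frac{l'}{l}\Big(\sum_i\big(1-Q(X_i;l)\big)\Big)^{-1/2},
\end{equation}
where $C$ is an absolute constant.

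\begin{proof}[Proof of Proposition \ref{anti}]
Consider the six partitions of $\T$ into intervals of length $\delta$ with endpoints in $(k/6+\mathbb Z)\delta$, for $k=0,\dots,5$. Their cores tile the circle. From each partition discard the interval containing $0$ in its interior, if there is one, and keep the others as cells. Call a cell \emph{single} if $x_0,\dots,x_n$ visit it exactly once, and this visit is in the core and at a time $j\le n/2$. If the configuration is $M$-sparse, one of the six partitions has at least $n/24-1$ single cells. This is at least $n/25$ when $n\ge600$. We may therefore fix one partition and replace sparseness by the event $\mathcal S$ that it has at least $n/25$ single cells.

\smallskip
\emph{Exploration.} Let $\cF_0$ be generated by $T$, $\phi^\perp$ and all the integrals $A_c$. Given $\cF_0$, the vectors $Z_c$ are independent. The constant $\int_0^1e^\phi$ is $\cF_0$-measurable, and so are the values of $F$ at the endpoints of the cells and of $F$ and $F'$ on the discarded interval. Inside a cell $c$, both $F$ and $F'$ are determined by $\cF_0$ and $Z_c$. For $x$ in the core, observing $F(x)$ amounts to observing $L_x$.

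For $j=0,\dots,n$, define $\cF_{j+1}$ by adding the following information to $\cF_j$.
\begin{itemize}
\item If $x_j$ lies in the core of a cell not visited before, we add $L_{x_j}$.
\item If $x_j$ lies in a cell $c$ and the previous case does not apply, we add the whole vector $Z_c$.
\item If $x_j$ lies in the discarded interval, we add nothing.
\end{itemize}
Then $x_j$ is $\cF_j$-measurable for every $j$. At each step we observe a function of at most one vector $Z_c$, and both the cell and the function are determined by $\cF_j$. By induction, the $Z_c$ remain independent given $\cF_j$. An unvisited cell keeps its law given $A_c$. A cell visited once, in its core, has the law \eqref{curve}--\eqref{cond}. For all other cells, $Z_c$ is known.

Put $\cF=\cF_{n+1}$. Both $\mathcal S$ and $q$ are $\cF$-measurable, and
\begin{equation}\label{sum}
\log(F^q)'(x_0)=\sum_{j<q}\Big(\phi(x_j)-\log\int_0^1e^\phi\Big)=Y+\sum_cX_c,
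\qquad X_c:=\sigma\psi_{c,2}(x_{j(c)})Z_{c,2}.
\end{equation}
Here $Y$ is $\cF$-measurable, and $c$ ranges over the cells visited exactly once, in the core and at a time $j(c)<q$. All single cells are among them, since $q>n/2$. The $X_c$ are independent given $\cF$.

\smallskip
\emph{Removing bad cells.} Fix $R\ge1$, and let $\tau(R)$ be the probability that a standard normal vector of $\R^3$ has norm greater than $R$. Call $c$ \emph{bad} if $P(|Z_c|>R\mid\cF)>1/4$. By Markov's inequality, each cell is bad with probability at most $4\tau(R)$. There are at most $Mn$ cells, so
\[
P(\text{more than $n/50$ cells are bad})\le200M\tau(R).
\]
Let $\mathcal O$ be the $\cF_0$-measurable event that $\osc_c\phi^\perp\le1$ for every cell. The function $\phi$ is uniformly continuous, and $\|\phi-\phi^\perp\|_\infty\le\sigma\sqrt\delta\max_{c,i}|Z_{c,i}|$ tends to $0$ in probability. Hence $P(\mathcal O)\to1$ as $n\to\infty$.

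\smallskip
\emph{Conclusion.} Take $n$ large. Suppose that $\mathcal S$ and $\mathcal O$ hold and that at most $n/50$ cells are bad. Then at least $n/50$ single cells are not bad. For each of them, Lemma \ref{onecell} and \eqref{tent} show that, conditionally on $\cF$,
\[
Q(X_c;l)\le\frac14+\frac14,\qquad\text{where }l:=\frac{\sigma\sqrt\delta}{1500R}.
\]
Apply \eqref{KR} to \eqref{sum} with $l'=2\varepsilon$, which exceeds $l$ for large $n$. As $n\delta=1/M$, we get
\[
P\big(|\log(F^q)'(x_0)|\le\varepsilon\mid\cF\big)\le C'\varepsilon R\sqrt M/\sigma,
\]
with $C'$ absolute. None of these bounds depends on $x_0$. Summing over the six partitions, the upper limit in the proposition is at most
\[
6\big(200M\tau(R)+C'\varepsilon R\sqrt M/\sigma\big).
\]
It remains to let $\varepsilon\to0$ and then $R\to\infty$.
\end{proof}

\subsection{Existence of periodic orbits}

We now confront Proposition \ref{anti} with the existence of an invariant density. The next lemma shows that such a density makes the orbits sparse and makes $(F^q)'$ close to $1$. We write $\|\cdot\|_\T$ for the distance to the nearest integer.

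\begin{lemma}\label{rigid}
Let $f$ be a $C^1$ circle diffeomorphism with irrational rotation number $\alpha$, whose invariant measure $\mu$ has a density $h$. Define $x_j$ and $q$ as above, with $f$ in place of $F$.
\begin{enumerate}
\item[(a)] The index $q=q_n$ does not depend on $x_0$, and $\log(f^{q_n})'\to0$ in $\mu$-measure as $n\to\infty$.
\item[(b)] Let $K$ be a positive integer. If $\|h\|_2^2\le K$ and $\|j\alpha\|_\T\ge1/(Kn)$ for $1\le j\le n$, then $(x_0,\dots,x_n)$ is $8K^3$-sparse for every $x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{semi}, the points $x_j$ are distinct, and the positive arc from $x_j$ to $x_k$ has $\mu$-mass equal to the fractional part of $(k-j)\alpha$.

(a) It follows that $q_n$ minimizes the fractional part of $j\alpha$ over $j\in(n/2,n]$. By minimality of the rotation, $\|q_n\alpha\|_\T\to0$. The map $H$ sends $\mu$ to Lebesgue measure, and it is injective outside countably many $\mu$-null intervals. So $h=\tilde h\circ H$ holds $\mu$-almost everywhere for some measurable $\tilde h$. Since translations are continuous in measure,
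\[
h\circ f^{q_n}=\tilde h(H+q_n\alpha)\longrightarrow h\quad\text{in $\mu$-measure}.
\]
Invariance of $\mu$ gives $(h\circ f^{q_n})\,(f^{q_n})'=h$ almost everywhere, and $h>0$ holds $\mu$-almost everywhere. This proves (a).

(b) The points $x_0,\dots,x_n$ cut the circle into arcs of $\mu$-mass at least $1/(Kn)$. Put $M=8K^3$. By the Cauchy--Schwarz inequality, such an arc of length at most $1/(Mn)$ contributes at least $M/(K^2n)$ to $\int h^2$. So there are at most $K^3n/M=n/8$ of these short arcs. A point which is not isolated is an endpoint of one of them, so at most $n/4$ points are not isolated. As there are at least $n/2$ indices $j\le n/2$, the configuration is sparse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\mathsf I$ be the event that $\alpha=\rho(F)$ is irrational. Conditionally on $g$, apply Theorem \ref{density} to $f_t=g+t$, for which $\rho(1)-\rho(0)=1$. Almost surely on $\mathsf I$, the invariant measure $\mu$ of $F$ has a density $h$. Moreover \eqref{pull} gives
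\[
E\big[\|h\|_2^2;\mathsf I\big]\le1,\qquad
P\big(\mathsf I,\ \|j\alpha\|_\T<a\big)\le2a\quad(j\ge1,\ a>0).
\]
Fix a positive integer $K$, and let $\mathsf I_n$ be the part of $\mathsf I$ on which the assumptions of Lemma \ref{rigid}(b) hold. By the last display, $P(\mathsf I_n)\ge P(\mathsf I)-3/K$.

For $\varepsilon>0$ let $D_n=\{x_0\in\T:|\log(F^q)'(x_0)|\le\varepsilon\}$. By Lemma \ref{rigid}(a), $\mu(D_n)\to1$ almost surely on $\mathsf I$. On $\mathsf I_n$, the Cauchy--Schwarz inequality gives $|D_n|\ge\mu(D_n)^2/K$, and every orbit is $8K^3$-sparse. By Fubini's theorem and dominated convergence,
\begin{multline*}
\int_\T P\Big((x_0,\dots,x_n)\text{ is $8K^3$-sparse and }|\log(F^q)'(x_0)|\le\varepsilon\Big)\dd x_0\\
\ge E\big[|D_n|;\mathsf I_n\big]\ge\frac1K\Big(P(\mathsf I)-\frac3K-o(1)\Big)
\end{multline*}
as $n\to\infty$. Letting $n\to\infty$ and then $\varepsilon\to0$, Proposition \ref{anti} yields $P(\mathsf I)\le3/K$. Since $K$ is arbitrary, $P(\mathsf I)=0$.

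Hyperbolicity follows from a standard argument, which we recall. Fix $g$ and integers $p$ and $k\ge1$. The function $(t,x)\mapsto f_t^k(x)-x-p$ is $C^1$, and its $t$-derivative is at least $1$. Its zero set is thus the graph $t=s(x)$ of a $C^1$ function, and $s'(x)=0$ exactly when $(f_{s(x)}^k)'(x)=1$. By Sard's theorem, for almost every $t$ no periodic orbit of $f_t$ has multiplier $1$. All periodic points of a circle homeomorphism have the same period, so they then form a compact discrete set, which is finite.
\end{proof}

\section{Comments}

\paragraph{Prevalence.}
The map $f\mapsto(f(0),\log f')$ identifies the orientation preserving $C^r$ diffeomorphisms of $\T$ with the abelian group $\T\times(C^{r-1}(\T)/\R)$. For $1\le r<3/2$ the law of $(T,\sigma B)$ lives on this group. Since $u$ is arbitrary in Theorem \ref{main}(i), every translate of this law is carried by Morse--Smale diffeomorphisms. These are therefore prevalent in the sense of \cite{HSY}. For $r\ge3$, Herman's theorem \cite{Her} shows that they are not.

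\paragraph{Singular invariant measures.}
For families as in Theorem \ref{density}, every singularity theorem for invariant measures becomes a mode-locking theorem. Indeed, if $\mu_t$ is singular whenever $\rho(t)$ is irrational and lies outside some null set, then $|\cI|=0$ by Theorem \ref{density} and \eqref{pull}. Note also that \eqref{pull} extends Tsujii's theorem to all homeomorphisms: for almost every $t$, the rotation number of $g+t$ is rational or of Roth type.

\paragraph{Smoother noise.}
Brownian regularity is borderline for the proof of Proposition \ref{anti}, in which about $n$ terms of size $n^{-1/2}$ add up to a fluctuation of order one. For a fractional Brownian motion of index $\mathsf H>1/2$, the same count gives $n^{1/2-\mathsf H}$, which tends to $0$. This suggests that irrational rotation numbers then have positive probability, so that $3/2$ would be the true threshold. We have no proof of this.

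\paragraph{The law of the period.}
Our argument gives no bound on the tail of the period of $F$. Is this tail polynomial, and how does the exponent depend on $\sigma$? The same question can be asked for the Dubins--Freedman homeomorphism.

\end{document}
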